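# Intersection Exponents of Fractional Brownian Motions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B^{\alpha_1}$ and $B^{\alpha_2}$ be independent fractional Brownian motions in $\mathbb R^d$ with $N_1$ and $N_2$ parameters. Suppose that $N_i/\alpha_i\le d$ and that $\varepsilon=N_1/\alpha_1+N_2/\alpha_2-d$ is positive. Restrict the parameters to convex cones filling fractions $\theta_1,\theta_2$ of their spaces. We prove that the two images avoid each other between the spatial scales $1$ and $R$ with probability $R^{-\xi+o(1)}$, and that $\xi/\varepsilon$ is the lower tail exponent of the intersection local time. For a half-space against the whole space, $\xi=\varepsilon$ exactly. For all cones, $\xi=2\theta_1\theta_2\varepsilon+O(\varepsilon^{9/8})$ as $\varepsilon\downarrow0$.

The exact value extends an identity of Lawler for Brownian motion to non-Markovian fields. The expansion is a rigorous counterpart of Duplantier's first-order renormalization group formula, which we obtain for any number of mutually avoiding paths.

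*Running head:* Intersection exponents of fractional Brownian motions

*AMS classification:* 60G22, 60G15, 60J55, 60G60, 82B41.

## 1 Introduction

A $(p,d)$-fractional Brownian motion of index $\gamma\in(0,1)$ is a continuous random field $B^\gamma:\mathbb R^p\to\mathbb R^d$ whose coordinates are independent copies of the centered Gaussian field $B_0^\gamma$ with covariance
$$R(s,s')=\tfrac12\big(|s|^{2\gamma}+|s'|^{2\gamma}-|s-s'|^{2\gamma}\big).$$
Let $B^{\alpha_1}$ and $B^{\alpha_2}$ be independent fields of this kind, indexed by $\mathbb R^{N_1}$ and $\mathbb R^{N_2}$. Put
$$Q_i=N_i/\alpha_i,\qquad \varepsilon=Q_1+Q_2-d .$$
Their images intersect when $\varepsilon>0$. We study the probability that they nevertheless miss each other over a long range of scales.

For Brownian motion this probability is governed by the *intersection exponents* [Burdzy and Lawler (1990)]. Lawler (1989) proved that the exponent for one path against two is $4-d$, and Lawler, Schramm and Werner (2001) computed the planar exponents. The exponents also determine the lower tails of intersection local times [Klenke and Mörters (2005)] and the packing measure of double points [Mörters and Shieh (2009)].

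The problem is a standard test of the renormalization group; see Aizenman (1985) and Felder and Fröhlich (1985). Duplantier (1988) predicted that $k$ paths avoid each other up to time $T$ with probability about $T^{-\zeta_k}$, where
$$\zeta_k=\tfrac18k(k-1)(4-d)+O\big((4-d)^2\big).\tag{1.1}$$
This expansion is formal, since $d$ is an integer.

For fractional Brownian motions, Wu and Xiao (2010) proved that the intersection local time exists and is continuous when $\varepsilon>0$. They raised the question of its liminf behavior, which depends on lower tails. Upper tails were studied by Chen, Li, Rosiński and Shao (2011), and a limit law at $\varepsilon=0$ was found by Bi and Xu (2016). Molchan (1999) and Mönch (2022) obtained persistence exponents for a single real-valued process. We know of no earlier determination of an intersection exponent in the non-Markovian case.

Our aim is to construct these exponents, to compute one family exactly, and to compute all of them to first order in $\varepsilon$. Here $\varepsilon$ varies continuously with the Hurst indices, so an expansion such as (1.1) has a literal meaning. Long-range interactions play the same role for spin systems in Slade (2018).

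Let $N=N_1+N_2$ and
$$X(z)=B^{\alpha_1}(s)-B^{\alpha_2}(t),\qquad z=(s,t)\in\mathbb R^N .$$
The field $X$ has stationary increments, and $X(c^{1/\alpha_1}s,c^{1/\alpha_2}t)$ has the same law as $cX(s,t)$. Each coordinate $X_0$ has variance $\sigma^2(z)=|s|^{2\alpha_1}+|t|^{2\alpha_2}$. We assume throughout that
$$\max(Q_1,Q_2)\le d<Q_1+Q_2.\tag{1.2}$$

The *scale* of a nonzero parameter $s$ of $B^{\alpha_i}$ is $\alpha_i\log|s|$. Let $\Gamma_i\subset\mathbb R^{N_i}$ be a nonempty open convex cone, possibly the whole space. Let $\theta_i$ be the fraction of the unit ball that it occupies, and put $\theta=\theta_1\theta_2$. Define
$$W(a,b)=\{(s,t)\in\Gamma_1\times\Gamma_2:\ s\text{ and }t\text{ have scales in }(a,b)\},$$
$$A(K)=\mathbb P\{X\text{ has no zero in }W(0,K)\}.$$
We prove that $A(K)=e^{-\xi K+o(K)}$ (Theorem 3.1), that $\xi=\varepsilon$ for a half-space against the whole space (Theorem 3.2), and that $\xi=2\theta\varepsilon+O(\varepsilon^{9/8})$ (Theorem 4.1). The analogue of (1.1) is Theorem 5.1.

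Two ideas replace the Markov property. First, we compare the fields with fields whose dependence across scales has finite range. Related truncations are familiar in persistence problems [Dembo and Mukherjee (2015)], but our comparison applies to arbitrary events. Second, seen from a typical intersection, $X$ looks as it does from the origin. This Palm property of local times, which is also the basis of Mönch (2022), leads to a solvable fixed point equation as $\varepsilon\downarrow0$.

Section 2 develops these tools. Section 3 treats existence, lower tails and the exact value. Section 4 proves the expansion, and Section 5 extends it to several paths.

We write $\lambda_p$ for Lebesgue measure on $\mathbb R^p$ and $D_r=\{z:|s|^{\alpha_1}<r,\ |t|^{\alpha_2}<r\}$. A star, as in $W^*$ or $\xi^*$, indicates that both cones are the whole spaces. Constants $c,C\in(0,\infty)$ may change from line to line.

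## 2 Preliminaries

By Theorem 3.3 of Wu and Xiao (2010) and its proof, $X$ has a jointly continuous local time. (For multidimensional parameters, see Lee and Xiao (2023) for the nearest-neighbor step of this method.) Thus, almost surely, there are Radon measures $L(x,\cdot)$ on $\mathbb R^N$, vaguely continuous in $x\in\mathbb R^d$, such that
$$\int f(z,X(z))\,dz=\iint f(z,x)\,L(x,dz)\,dx\qquad(f\ge0).\tag{2.1}$$
The measure $L(x,\cdot)$ is carried by $X^{-1}(x)$ and charges no hyperplane $\{z_j=a\}$. It is the vague limit of $p_h(X(z)-x)\,dz$ as $h\downarrow0$, where $p_h$ is the heat kernel. So, for open $O$, $L(x,O)$ is a fixed Borel functional of the restriction of $X-x$ to $O$.

The intersection local time is $L=L(0,\cdot)$. Under the dilation $(s,t)\mapsto(c^{1/\alpha_1}s,c^{1/\alpha_2}t)$ it is multiplied, in law, by $c^\varepsilon$. The standard moment formulas give
$$\mathbb EL(dz)=\pi(z)\,dz,\qquad \pi(z):=(2\pi)^{-d/2}\sigma(z)^{-d},$$
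$$\mathbb E\prod_{j=1}^nL(dz_j)\le\prod_{j=1}^n\big[2\pi\operatorname{Var}(X_0(z_j)\mid X_0(z_k),\,k<j)\big]^{-d/2}dz_j .\tag{2.2}$$
By Lemma 2.1 of Wu and Xiao (2010), with $s_0=0$ and $t_0=0$,
$$\operatorname{Var}(X_0(z)\mid X_0(z_1),\dots,X_0(z_n))\ge c\Big(\min_{0\le k\le n}|s-s_k|^{2\alpha_1}+\min_{0\le k\le n}|t-t_k|^{2\alpha_2}\Big).\tag{2.3}$$
This rests on the strong local nondeterminism of Pitt (1978), which is proved by testing against a bump function. The constant is therefore uniform for indices in a compact subset of $(0,1)$. The same will be true of the constants in Lemmas 2.2 and 2.3.

**Lemma 2.1.** *Let $V_K=D_1\setminus W^*(-K,0)$. For $0<\eta<\varepsilon$ and $n\ge1$, there is $C$ such that $\mathbb EL(V_K)^n\le Ce^{-nK(\varepsilon-\eta)}$ for all $K>0$.*

**Proof.** By symmetry, consider the part where $|s|^{\alpha_1}\le e^{-K}$. Put $a_1=Q_1-\varepsilon+\eta$ and $a_2=Q_2-\eta$. Then $a_1+a_2=d$, and $0<a_i<Q_i$ by (1.2). By (2.3), the $j$th factor in (2.2) is at most
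$$C\sum_{k,l<j}|s_j-s_k|^{-\alpha_1a_1}|t_j-t_l|^{-\alpha_2a_2}.$$
Its integral in $z_j$ is at most $Ce^{-K(Q_1-a_1)}$. Integrate in the order $z_n,\dots,z_1$. ∎

We next record some estimates in the reproducing kernel Hilbert space $\mathcal H$ of $B_0^\gamma$. By the harmonizable representation, every $f\in C_c^\infty(\mathbb R^p\setminus\{0\})$ belongs to $\mathcal H$, with
$$\|f\|_{\mathcal H}^2=c_\gamma\int|\tilde f|^2d\nu,\qquad \tilde f(\omega)=|\omega|^{p+\gamma}\hat f(\omega),\qquad \nu(d\omega)=|\omega|^{-p}d\omega .$$
Fix a smooth $\varphi\ge0$, supported in $(-1,1)$, with $\sum_{j\in\mathbb Z}\varphi(\cdot-j)=1$. Put
$$\varphi_j(s)=\varphi(\gamma\log|s|-j),\qquad \psi_j(\omega)=\min\{e^{j/\gamma}|\omega|,\ (e^{j/\gamma}|\omega|)^{-1}\}.$$
Then $\sum_j\psi_j\le C$ and $\int\psi_j\,d\nu\le C$. If $f(s)=e^jF(e^{-j/\gamma}s)$, where $F$ is smooth and supported in $\operatorname{supp}\varphi_0$, integration by parts gives
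$$|\tilde f|\le C\|F\|_{C^{p+2}}\,\psi_j.\tag{2.4}$$
Finally, let $n\ge3$ and $\lambda=e^{-n/\gamma}$. For $x,y$ with scales in $[-1,1]$, the function
$$\lambda^{-\gamma}R(\lambda x,y)=\tfrac12\lambda^\gamma|x|^{2\gamma}+\tfrac12\lambda^{-\gamma}\big(|y|^{2\gamma}-|y-\lambda x|^{2\gamma}\big)\tag{2.5}$$
and each of its derivatives is $O(\lambda^\gamma+\lambda^{1-\gamma})=O(e^{-cn})$.

A random variable *depends on the scales in $[a,b]$* if it is a function of the fields at parameters with those scales.

**Lemma 2.2.** *Consider finitely many independent fractional Brownian motions. For every large integer $g$, there are $\delta=Ce^{-cg}\le1/2$ and a law $\mathbb P_g$ under which the fields are independent, centered, Gaussian and continuous off the origin, with the following properties.*

*(i) Each field has its original law on every interval of scales $[j,j+1]$. Its values at parameters whose scales differ by at least $g+2$ are uncorrelated.*

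*(ii) If $a$ and $K\ge1$ are integers, and $F\in[0,1]$ depends on the scales in $[a,a+K]$, then*
$$\mathbb E_gF\le e^{\delta K}(\mathbb EF)^{1-\delta},\qquad \mathbb EF\le e^{\delta K}(\mathbb E_gF)^{1-\delta},\qquad|\mathbb EF-\mathbb E_gF|\le C\delta K .$$

**Proof.** Consider one coordinate of one field. Put $R_{jk}(s,s')=\varphi_j(s)\varphi_k(s')R(s,s')$ and $R_g=\sum_{|j-k|\le g}R_{jk}$. This kernel equals $R$ when the scales differ by at most $g-2$, and vanishes when they differ by at least $g+2$. We show that it is a covariance satisfying (ii).

On the scales in $[a,a+K]$ we have $R_g=R-T$, where $T$ is the sum of the $R_{jk}$ with $a\le j,k\le a+K$ and $|j-k|>g$. By (2.5) and the two-variable form of (2.4),
$$|\tilde T(\omega,\omega')|\le C\sum_{j,k}e^{-c|j-k|}\psi_j(\omega)\psi_k(\omega'),$$
with the same range of summation. Hence $\sup|\tilde T|$ and $\sup_\omega\int|\tilde T(\omega,\cdot)|\,d\nu$ are at most $Ce^{-cg}$, while $\iint|\tilde T|\,d\nu\,d\nu\le CKe^{-cg}$.

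It follows that $T$ defines a self-adjoint Hilbert–Schmidt operator on $\mathcal H$. With $\eta=Ce^{-cg}$, its eigenvalues satisfy $|e_i|\le\eta$, by Schur's test, and $\sum e_i^2\le K\eta^2$.

Let $\chi_i$ be the independent standard normal variables corresponding to its eigenvectors. Under the density
$$\mathcal D=\prod_i(1-e_i)^{-1/2}\exp\Big(-\frac{e_i\chi_i^2}{2(1-e_i)}\Big),$$
the field is Gaussian with covariance $R-T$. The resulting laws on different intervals of scales are consistent, and they define $\mathbb P_g$. For $1\le|b|\le1/(4\eta)$,
$$\mathbb E\mathcal D^b=\prod_i(1-e_i)^{(1-b)/2}\big(1+(b-1)e_i\big)^{-1/2}\le e^{Cb^2K\eta^2}.$$
The same bound holds for the product of the densities over all coordinates and fields. With $b=1/(4\eta)$, Hölder's inequality gives
$$\mathbb E_gF\le(\mathbb EF)^{1-1/b}(\mathbb E\mathcal D^b)^{1/b},\qquad \mathbb EF\le(\mathbb E_gF)^{1-1/b}(\mathbb E\mathcal D^{1-b})^{1/b}.$$
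These are the first two inequalities in (ii). They imply the third, since $x^{1-\delta}-x\le\delta$ on $[0,1]$. ∎

We shall use the following consequence. Let $M\ge1$ be an integer and $M'=M+g+2$. Suppose that $F_1,\dots,F_n\in[0,1]$ depend on intervals of scales of length $M$ whose left endpoints are integers spaced $M'$ apart. These variables are independent under $\mathbb P_g$. Applying (ii) to their product and then to each factor gives
$$\mathbb E\prod F_i\le e^{2\delta nM'}\prod(\mathbb EF_i)^{(1-\delta)^2},\qquad\Big|\mathbb E\prod F_i-\prod\mathbb EF_i\Big|\le C\delta nM'.\tag{2.6}$$

**Lemma 2.3.** *Let $M\ge3$ be an integer, $0<r\le e^{-2M}$ and $W=W(-M,0)$. Put $X^z=(X(z+w)-X(z))_{w\in \overline{D}_r}$. For every Borel function $F\ge0$,*
$$\mathbb E\int_WF(z,X^z)\,L(dz)\le(1+Ce^{-cM})\int_W\mathbb EF(z,X^0)\,\pi(z)\,dz .$$

**Proof.** Let $|s|=1$. By (2.4) and (2.5), $\|\varphi_jR(s,\cdot)\|_{\mathcal H}\le Ce^{-c|j|}$ for $j\le-3$. So the function $f=R(s,\cdot)-\sum_{j\le-M}\varphi_jR(s,\cdot)$ has norm at most $1+Ce^{-cM}$. It equals $1$ at $s$ and vanishes on $\{|w|^\gamma\le e^{-M}\}$. By the reproducing property and the Cauchy–Schwarz inequality,
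$$\operatorname{Var}\big(B_0^\gamma(s)\mid B_0^\gamma(w),\ |w|^\gamma\le e^{-M}\big)\ge(1+Ce^{-cM})^{-2}.$$
Apply this to both fields, using scaling and stationarity of increments. For $z\in W$ we obtain $\operatorname{Var}(X_0(z)\mid X^z)\ge(1+Ce^{-cM})^{-2}\sigma^2(z)$. Therefore
$$\mathbb E[p_h(X(z))\mid X^z]\le(1+Ce^{-cM})^d\,\pi(z).$$
Suppose that $F$ is bounded and continuous, and vanishes for $z$ outside a compact subset of $W$. The assertion then follows from vague convergence and Fatou's lemma, since $X^z$ has the law of $X^0$. An inequality between two finite measures that holds for all such $F\geq 0$ holds for all Borel $F\ge0$. ∎

**Lemma 2.4.** *Let $W=W(a,b)$ with $a,b$ finite. Almost surely, $X$ has a zero in $W$ if and only if $L(W)>0$.*

**Proof.** Only the forward implication needs proof. Let $G=\{x:L(x,W)>0\}$. We first show that $\lambda_d(X(W)\setminus G)=0$ almost surely.

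Put $W_k=W^*(-k-1,-k)$. Call $k$ *good for $z$* if the map $w\mapsto X(z+w)-X(z)$ on $W_k$ is bounded by $\Lambda e^{-k}$ and has an occupation density bounded by $\Lambda e^{-k\varepsilon}$. The probability of this event does not depend on $k$ or $z$, and tends to $1$ as $\Lambda\to\infty$. Apply (2.6) with $M=1$ and fixed $g$. We can choose $\Lambda$ so that, for large $J$, the probability that no $k\in[J,2J]$ is good for $z$ is at most $e^{-4(Q_1+Q_2)J}$.

Take an $e^{-3J}$-net of $W$ in the metric $\sigma(z-z')$, with $O(e^{3(Q_1+Q_2)J})$ points. By the Borel–Cantelli lemma, almost surely, for all large $J$ every net point has a good $k\in[J,2J]$.

Now let $z'\in W$, let $z$ be a nearest net point, and let $k$ be good for $z$. For large $J$ we have $z+W_k\subset W$, and Hölder continuity gives $|X(z)-X(z')|\le e^{-2J}$. By (2.1), almost every point of $z+W_k$ is mapped into $G$. Hence
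$$\lambda_d\big(G\cap\{x:|x-X(z')|\le(\Lambda+1)e^{-k}\}\big)\ge\frac{\lambda_N(W_k)}{\Lambda e^{-k\varepsilon}}=ce^{-kd}.$$
Thus no point of $X(W)$ is a density point of $G^c$, which proves the claim.

By Fubini's theorem, $\mathbb P\{x\in X(W),\ L(x,W)=0\}=0$ for some $x$. The Cameron–Martin space of $B_0^{\alpha_1}$ contains a function equal to $1$ on the scales in $[a,b]$. So $X-x$ and $X$ have equivalent laws on $W$, and the probability also vanishes for $x=0$. ∎

## 3 Intersection exponents and lower tails of intersection local times

Let $\ell=L(W(-\infty,0))$ be the intersection local time of the parts of the two cones inside the unit balls.

**Theorem 3.1.** *Assume (1.2). There is $\xi=\xi(\Gamma_1,\Gamma_2)\in(0,\infty)$ such that*
$$A(K)=e^{-\xi K+o(K)}\quad(K\to\infty),\qquad \mathbb P\{\ell\le u\}=u^{\xi/\varepsilon+o(1)}\quad(u\downarrow0).$$

**Theorem 3.2.** *Assume (1.2). If $\Gamma_1$ is a half-space and $\Gamma_2=\mathbb R^{N_2}$, then $cu\le\mathbb P\{\ell\le u\}\le Cu$ for small $u$. Consequently*
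$$\xi=\frac{N_1}{\alpha_1}+\frac{N_2}{\alpha_2}-d .$$

**Remark 3.3.** For $N_1=N_2=1$ and $\alpha_1=\alpha_2=1/2$, Theorem 3.2 gives Lawler's value $4-d$ in dimensions $2$ and $3$. In that case the tail formula in Theorem 3.1 is of the form proved by Klenke and Mörters (2005). The proof of Theorem 3.2 is a mass transport argument, in the spirit of Lawler's last-exit decomposition and of Mönch (2022).

**Proof of Theorem 3.1.** By scaling, (2.6) and the monotonicity of $A$,
$$\liminf_{K\to\infty}\frac{-\log A(K)}K\ge(1-\delta)^2\,\frac{-\log A(M)}{M+g+2}-2\delta.\tag{3.1}$$
Let $M\to\infty$ along a sequence realizing the limit superior, and then let $g\to\infty$. This shows that the limit $\xi$ exists in $[0,\infty]$.

Since $\mathbb EL(W(0,1))>0$, we have $A(1)<1$. Taking $M=1$ and $g$ large in (3.1) gives $\xi>0$.

For finiteness, let $f(s)=|s|^\gamma\sum_{j=0}^K\varphi_j(s)$. By (2.4), $\|f\|_{\mathcal H}^2\le CK$. Let $S$ be the symmetric convex set of paths bounded strictly by $\Lambda|s|^\gamma$ in absolute value on the scales in $[0,K]$. The Gaussian correlation inequality [Royen (2014)] says that symmetric convex events are positively correlated. It gives $\mathbb P\{B_0^\gamma\in S\}\ge2^{-K}$ for a suitable $\Lambda$. By the Cameron–Martin formula and symmetry,
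$$\mathbb P\{B_0^\gamma-\Lambda f\in S\}\ge e^{-\Lambda^2\|f\|_{\mathcal H}^2/2}\,2^{-K}\ge e^{-CK}.$$
On this event $B_0^\gamma$ is positive on those scales. Requiring the first coordinate of $B^{\alpha_1}$ to be positive and that of $B^{\alpha_2}$ to be negative gives $A(K)\ge e^{-CK}$.

We turn to the lower tail. Fix $v>0$, $M$ and $g$. If $\ell\le u$, then
$$L(W(-a-M,-a))\le ve^{-\varepsilon a}\qquad\text{for all }0\le a\le\varepsilon^{-1}\log(v/u).$$
Each of these events has probability $A_v=\mathbb P\{L(W(-M,0))\le v\}$. By (2.6),
$$\liminf_{u\downarrow0}\frac{\log\mathbb P\{\ell\le u\}}{\log u}\ge\frac1\varepsilon\Big[(1-\delta)^2\frac{-\log A_v}{M+g+2}-2\delta\Big].$$
By Lemma 2.4, $A_v\downarrow A(M)$ as $v\downarrow0$. Letting $v\to0$, then $M\to\infty$, then $g\to\infty$ shows that the left side is at least $\xi/\varepsilon$.

Conversely, if $X$ has no zero in $W(-K,0)$, then $\ell\le L(V_K)$. Lemma 2.1 and Markov's inequality give
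$$\mathbb P\{\ell\le e^{-K(\varepsilon-2\eta)}\}\ge A(K)-Ce^{-nK\eta}.$$
Choose $n>\xi/\eta$, so that the right side is $e^{-\xi K+o(K)}$. Letting $\eta\downarrow0$ gives the matching bound. ∎

**Proof of Theorem 3.2.** We may assume that $\Gamma_1=\{s:s^{(1)}>0\}$, where $s^{(1)}$ is the first coordinate. Put $W=W(-\infty,0)$. For every $z$, the variable $L(X(z),z+W)$ has the law of $\ell$. So for any cube $I$, (2.1) gives
$$\lambda_N(I)\,\mathbb P\{\ell\le u\}=\mathbb E\int L(x,F_x)\,dx,\qquad F_x=\{z\in I:L(x,z+W)\le u\}.\tag{3.2}$$

For the upper bound, take $I$ of diameter less than $1$. If $z\in F_x$, the part of $I$ with first coordinate greater than that of $z$ lies in $z+W$, apart from a subset of a coordinate hyperplane. It therefore has $L(x,\cdot)$-measure at most $u$. Letting the first coordinate of $z$ decrease to its infimum over $F_x$ gives $L(x,F_x)\le u$. Hence (3.2) is at most $u\,\mathbb E\lambda_d(X(I))\le Cu$.

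For the lower bound, take $I=[-1,1]^N$ and $I'=[-2,2]^N$. Let
$$G_u=\{x:\ L(x,I)\ge u,\ x\notin X(I'\setminus I)\}.$$
For $x\in G_u$, continuity provides $a$ such that $L(x,I\cap\{s^{(1)}>a\})=u$. Every point of $I\cap\{s^{(1)}>a\}$ belongs to $F_x$, because $I+W\subset I'$. So (3.2) is at least $u\,\mathbb E\lambda_d(G_u)$.

The sets $G_u$ increase as $u\downarrow0$. It remains to show that their union has positive measure with positive probability. Choose $f_i\ge0$ in $C_c^\infty(\mathbb R^{N_i}\setminus\{0\})$, equal to $1$ on $[-2,2]^{N_i}\setminus[-1,1]^{N_i}$. By the support theorem for Gaussian measures, with positive probability $X$ stays within $1/4$ of $(f_1(s)+f_2(t),0,\dots,0)$ on $I'$. On this event $X(I'\setminus I)$ misses $\{|x|<1/2\}$, whereas $\int_{|x|<1/2}L(x,I)\,dx>0$.

This proves the tail estimate, and Theorem 3.1 gives $\xi/\varepsilon=1$. ∎

These tails determine the order of the liminf behavior asked about by Wu and Xiao. The correction is a power of the logarithm rather than of the iterated logarithm.

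**Corollary 3.4.** *Assume (1.2). Almost surely, for $z=0$ and for $L$-almost every $z$,*
$$\liminf_{r\to0}\frac{\log\big(r^{-\varepsilon}L(z+D_r)\big)}{\log\log(1/r)}=-\frac{\varepsilon}{\xi^*}.$$

**Proof.** Let $z=0$. The lower bound follows from Theorem 3.1 and the Borel–Cantelli lemma along $r=e^{-n}$.

For the upper bound, fix $0<b<1/\xi^*$ and $0<\eta<\varepsilon/2$. For $J=2^i$, put $K=\lceil b\log J\rceil$ and $g=K^2$. Consider the $J$ sets $W^*(-a-K,-a)$ with $a=n(K+g+2)$ and $J\le n<2J$. By (2.6), the probability that they all contain zeros is at most
$$(1-J^{-b\xi^*+o(1)})^J+CJK^2e^{-cK^2}.$$
By Lemma 2.1 with a high moment, outside an event of probability $C/J$ we have, for all these $a$,
$$L\big(D_{e^{-a}}\setminus W^*(-a-K,-a)\big)\le e^{-\varepsilon a}e^{-K(\varepsilon-2\eta)}.$$
Both error probabilities are summable in $i$. Hence, for all large $i$, some $r=e^{-a}$ satisfies $r^{-\varepsilon}L(D_r)\le J^{-b(\varepsilon-2\eta)}$. Since $\log a\sim\log J$, letting $b\uparrow1/\xi^*$ and $\eta\downarrow0$ gives the upper bound.

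At a zero $z$, the assertion is a property of $X^z$. Lemma 2.3 and scaling extend it to $L$-almost every $z$. ∎

## 4 Intersection exponents near the critical dimension

In this section $N_1,N_2,d$ and the cones are fixed. The indices vary in a compact subset of $(0,1)$, and $\varepsilon\downarrow0$. All constants and error terms are uniform in the indices. Since $Q_1,Q_2>1$, we may assume that $d-Q_i>1/2$, so (1.2) holds.

**Theorem 4.1.** *As $\varepsilon\downarrow0$,*
$$\xi(\Gamma_1,\Gamma_2)=2\theta_1\theta_2\,\varepsilon+O(\varepsilon^{9/8}).$$

The proof also identifies the limit law of the intersection local time. Put $\mathfrak m=\mathbb EL(D_1)$. By scaling, $(1-e^{-\varepsilon})\mathfrak m=\int_{D_1\setminus D_{1/e}}\pi(z)\,dz$, so $\mathfrak m\asymp1/\varepsilon$.

**Theorem 4.2.** *As $\varepsilon\downarrow0$, the variable $\ell/\mathfrak m$ converges in law to the Gamma distribution with Laplace transform $(1+\lambda/2)^{-2\theta}$.*

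**Remark 4.3.** For two one-sided paths, $\theta=1/4$ and the limit is a multiple of the square of a normal variable. This agrees with the law found at $\varepsilon=0$ by Bi and Xu (2016). We do not claim that the error exponent $9/8$ is optimal.

Set
$$M=\lceil\varepsilon^{-1/4}\rceil,\qquad g=\lceil\varepsilon^{-1/8}\rceil,\qquad M'=M+g+2 .$$
Then $\delta$, $e^{-cg}$ and $e^{-cM}$ are smaller than every power of $\varepsilon$. Put
$$W=W(-M,0),\qquad Y=L(D_1)/\mathfrak m,\qquad Z=L(W)/\mathfrak m .$$
The integral of $\pi$ over $D_1\setminus D_{e^{-M}}$ is $(1-e^{-\varepsilon M})\mathfrak m$. The part where $|s|^{\alpha_1}\le e^{-M}$ or $|t|^{\alpha_2}\le e^{-M}$ contributes $O(1)$, because $d-Q_i>1/2$. Since $\pi$ is radial in $s$ and in $t$,
$$\mathbb EZ=\theta\varepsilon M\,(1+O(\varepsilon^{1/4})).\tag{4.1}$$

Define a probability measure on pairs consisting of a sample and a point $z\in W$ by
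$$\widehat{\mathbb E}F=\frac1{\mathbb EL(W)}\,\mathbb E\int_WF\,L(dz).$$
Thus $\widehat{\mathbb E}f(Z)=\mathbb E[Zf(Z)]/\mathbb EZ$. Let $r=e^{-(d+1)M}$, so that $r^\varepsilon=1-O(\varepsilon M)$. Define
$$\widehat Y=\frac{L(z+D_r)}{r^\varepsilon\mathfrak m},\qquad\Delta=\frac{L(W\setminus(z+D_r))}{\mathfrak m},\qquad W^\varrho=\{z\in W:z+D_\varrho\not\subset W\}.$$
If $z\notin W^r$, then
$$Z=r^\varepsilon\widehat Y+\Delta.\tag{4.2}$$
The next lemma shows that the size-biased law of $Z$ is close to the law of $Y$.

**Lemma 4.4.**

*(i) The law of $\widehat Y$ under $\widehat{\mathbb P}$ is at most $1+Ce^{-cM}$ times the law of $Y$. In particular, their total variation distance is at most $Ce^{-cM}$.*

*(ii) For $\varrho\le r$, $\int_{W^\varrho}\pi(z)\,dz\le Ce^{dM}\varrho$. In particular, $\widehat{\mathbb P}\{z\in W^r\}\le Ce^{-M}$.*

*(iii) $\widehat{\mathbb E}\Delta\le C\varepsilon M$.*

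**Proof.** Part (i) is Lemma 2.3 combined with scaling.

For (ii), note that $\pi\le e^{dM}$ on $W$. If $z\in W^\varrho$, then $s$ or $t$ lies within Euclidean distance $\varrho$ of the boundary of its cone or of one of two spheres. Convexity gives $\lambda_N(W^\varrho)\le C\varrho$. Also $\mathbb EL(W)\ge c$ by (4.1).

For (iii), (2.2) and (2.3) give
$$\widehat{\mathbb E}\Delta\le\frac C{\mathfrak m}\sup_{z\in W}\ \sum_{z^\circ}\int_{W\setminus(z+D_r)}\sigma(z'-z^\circ)^{-d}\,dz',$$
where $z^\circ$ ranges over $(0,0),(s,0),(0,t),(s,t)$. In all four integrals, $r\le\sigma(z'-z^\circ)\le C$. Each is therefore at most $C\int_r^C\varrho^{\varepsilon-1}d\varrho\le CM$. ∎

**Proof of Theorem 4.2.** Since $\mathbb EY=1$, every sequence of indices with $\varepsilon\to0$ has a subsequence along which $Y$ converges in law. Let $\phi$ be the limiting Laplace transform, and put $\Psi(\lambda)=\int_0^\lambda\phi(v)\,dv$.

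By (4.2) and Lemma 4.4, $\widehat{\mathbb E}e^{-vZ}\to\phi(v)$ locally uniformly. Hence, uniformly for $\lambda$ in bounded sets,
$$1-\mathbb Ee^{-\lambda Z}=\mathbb EZ\int_0^\lambda\widehat{\mathbb E}e^{-vZ}\,dv=\theta\varepsilon M\,\big(\Psi(\lambda)+\lambda\,o(1)\big).\tag{4.3}$$

The variables
$$Z_i=e^{\varepsilon iM'}L\big(W(-iM'-M,-iM')\big)/\mathfrak m,\qquad i\ge0,$$
all have the law of $Z$. Let $n=\lfloor\varepsilon^{-2}/M'\rfloor$ and $S=\sum_{i<n}e^{-\varepsilon iM'}Z_i$. Then $S\le\ell/\mathfrak m$. Moreover, $\mathbb E\ell/\mathfrak m=\theta$, and $\mathbb ES\to\theta$ by (4.1). So $\ell/\mathfrak m-S\to0$ in $L^1$.

By the second inequality in (2.6),
$$\mathbb Ee^{-\lambda\ell/\mathfrak m}=\prod_{i<n}\mathbb E\exp\big(-\lambda e^{-\varepsilon iM'}Z\big)+o(1).$$
By (4.3), the logarithm of the product is asymptotic to a Riemann sum of mesh $\varepsilon M'$. Its tail is controlled by $\Psi(v)\le v$. Therefore
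$$\mathbb Ee^{-\lambda\ell/\mathfrak m}\longrightarrow\exp\Big(-\theta\int_0^\infty\Psi(\lambda e^{-u})\,du\Big)=\exp\Big(-\theta\int_0^\lambda\frac{\Psi(v)}v\,dv\Big).\tag{4.4}$$

When both cones are the whole spaces, the left side tends to $\phi(\lambda)=\Psi'(\lambda)$. Differentiating the resulting identity gives $\lambda\Psi''=-\Psi\Psi'$. One integration yields
$$\lambda\Psi'=\Psi-\tfrac12\Psi^2 .$$
Thus $(\lambda/\Psi)'=1/2$. Since $\lambda/\Psi(\lambda)\to1$ as $\lambda\downarrow0$,
$$\Psi(\lambda)=\frac{\lambda}{1+\lambda/2}.\tag{4.5}$$
Substitution in (4.4) gives $(1+\lambda/2)^{-2\theta}$, independently of the subsequence. ∎

Convergence in law does not determine the probability of an intersection, since intersections might carry very little local time. The following negative moment bounds rule this out.

**Lemma 4.5.** *For small $\varepsilon$, we have $\mathbb EY^{-3/2}\le C$ and $\widehat{\mathbb E}Z^{-3/2}\le C$. Moreover,*
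$$1-A(M)=\theta\varepsilon M\,\big(\mathbb EY^{-1}+O(\varepsilon^{1/8})\big).\tag{4.6}$$

**Proof.** First take both cones to be the whole spaces. Since $\Psi(40)>1.9$, (4.3) and (4.5) give $\mathbb Ee^{-40Z}\le e^{-1.9\varepsilon M}$ for small $\varepsilon$. For $\lambda>40$, let $n=\lfloor\log(\lambda/40)/(\varepsilon M')\rfloor$. Then $\lambda Y\ge40\sum_{i<n}Z_i$. By (2.6),
$$\mathbb Ee^{-\lambda Y}\le\exp\big(2\delta nM'-1.9(1-\delta)^2\varepsilon Mn\big)\le e^{-1.8\varepsilon M'n}\le C\lambda^{-1.8}.$$
Integrating against $\lambda^{1/2}d\lambda$ gives $\mathbb EY^{-3/2}\le C$.

Now let the cones be arbitrary, and put $r_j=re^{-j}$. If $z\in W^{r_j}\setminus W^{r_{j+1}}$, then $L(W)\ge L(z+D_{r_{j+1}})$. Apply Lemma 2.3 with radius $r_{j+1}$, together with Lemma 4.4(ii). For $b=1$ and $b=3/2$ we obtain
$$\widehat{\mathbb E}[Z^{-b};\,z\in W^r]\le C\sum_{j\ge0}r_{j+1}^{-b\varepsilon}\,e^{dM}r_j\le Ce^{-M}.\tag{4.7}$$
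Off $W^r$ we have $Z\ge r^\varepsilon\widehat Y$. Lemma 4.4(i) now gives $\widehat{\mathbb E}Z^{-3/2}\le C$.

Also off $W^r$, (4.2) gives
$$0\le(r^\varepsilon\widehat Y)^{-1}-Z^{-1}\le(r^\varepsilon\widehat Y)^{-6/5}\Delta^{1/5}.$$
By Hölder's inequality, the right side has $\widehat{\mathbb P}$-mean at most $C(\varepsilon M)^{1/5}=O(\varepsilon^{1/8})$.

Lemma 4.4(i), (ii) and the bound on $\mathbb EY^{-3/2}$ imply, again by Hölder's inequality, that
$$\widehat{\mathbb E}[\widehat Y^{-1};\,z\notin W^r]=\mathbb EY^{-1}+O(e^{-cM}).$$
Together with (4.7), this proves $\widehat{\mathbb E}Z^{-1}=\mathbb EY^{-1}+O(\varepsilon^{1/8})$. Finally, Lemma 2.4 gives
$$1-A(M)=\mathbb P\{Z>0\}=\mathbb EZ\cdot\widehat{\mathbb E}Z^{-1},$$
and (4.6) follows from (4.1). ∎

Since $1\le\mathbb EY^{-1}\le C$, the probability $q=1-A(M)$ is comparable to $\varepsilon M$. It remains to pass from one interval of scales to arbitrarily many.

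**Lemma 4.6.** *As $\varepsilon\downarrow0$, $\xi=(1+O(\varepsilon^{1/8}))\,q/M$.*

**Proof.** The lower bound is (3.1), because $-\log A(M)\ge q$ and $g/M=O(\varepsilon^{1/8})$.

For the upper bound, let $E_{jk}$ be the event that $X$ has a zero with $s$ of scale in $[j,j+1]$ and $t$ of scale in $[k,k+1]$. We claim that
$$\mathbb P(E_{jk})\le Ce^{-c|j-k|}.\tag{4.8}$$
By symmetry and scaling, take $j<k=0$, and put $\varrho=e^{j/2}$. Outside an event of probability $C\varrho$, we have $|B^{\alpha_1}|\le\varrho$ on the scales in $[j,j+1]$.

Cover the parameters of $B^{\alpha_2}$ with scales in $[0,1]$ by $C\varrho^{-Q_2}$ balls of radius $\varrho^{1/\alpha_2}$, centered at such parameters. Put $\varrho'=\varrho^{1-1/(4d)}$. Suppose that $|B^{\alpha_2}|\le\varrho$ somewhere in a given ball. Then either its value at the center has norm at most $2\varrho'$, or its oscillation on the ball exceeds $\varrho'$. Each alternative has probability at most $C\varrho^{d-1/4}$. Since $d-Q_2>1/2$, summing over the balls proves (4.8).

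Fix an integer $K$, and consider the following finite family of events:

- for $0\le i\le K/(M-g)$, the event that $X$ has a zero in $W(i(M-g),\,i(M-g)+M)$;
- the events $E_{jk}$ with $0\le j,k<K$ and $|j-k|\ge g-1$.

If none occurs, $X$ has no zero in $W(0,K)$. Indeed, the first kind covers all zeros whose two scales differ by less than $g$, and the second kind covers the rest.

Under $\mathbb P_g$, events of the first kind have probability at most $q+C\delta M$, by Lemma 2.2(ii). The events $E_{jk}$ still satisfy (4.8), by Lemma 2.2(i).

Each event involves an interval of scales of length at most $M$ for each field. Call two events neighbors if, for some field, their intervals are less than $g+2$ apart. Under $\mathbb P_g$, an event is independent of the collection of all its non-neighbors. The probabilities of an event and its neighbors sum to at most $C(q+\delta M+Me^{-cg})\le C\varepsilon M$.

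We use the Lovász local lemma [Alon and Spencer (2016), Lemma 5.1.1]. It states that if numbers $x(E)\in[0,1)$ satisfy
$$\mathbb P_g(E)\le x(E)\prod_{E'\text{ neighbor of }E}(1-x(E')),$$
then none of the events occurs with probability at least $\prod_E(1-x(E))$. The hypothesis holds with $x(E)=(1+C'\varepsilon M)\mathbb P_g(E)$, for a suitable constant $C'$ and small $\varepsilon$. Consequently
$$-\log\mathbb P_g\{X\ne0\text{ on }W(0,K)\}\le(1+C\varepsilon M)\Big[\Big(\frac K{M-g}+1\Big)(q+C\delta M)+CKe^{-cg}\Big].$$
By Lemma 2.2(ii), the left side is at least $-(1-\delta)\log A(K)-\delta K$. Dividing by $K$ and letting $K\to\infty$ gives the upper bound. ∎

**Proof of Theorem 4.1.** Lemmas 4.5 and 4.6 give
$$\xi=\theta\varepsilon\big(\mathbb EY^{-1}+O(\varepsilon^{1/8})\big),$$
and $Y$ does not depend on the cones. For a half-space against the whole space, $\theta=1/2$ and $\xi=\varepsilon$ by Theorem 3.2. Hence
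$$\mathbb EY^{-1}=2+O(\varepsilon^{1/8}).\tag{4.9}$$
Substituting this for general cones proves the theorem. ∎

The constant $2$ in (4.9) also follows, without the error rate, from (4.5) and uniform integrability. The fixed point equation and the exact exponent thus give the same coefficient independently.

## 5 Mutual avoidance of several paths

**Theorem 5.1.** *Fix $d\ge3$ and $k\ge2$. Let $B_1,\dots,B_k$ be independent $(1,d)$-fractional Brownian motions of index $H<2/d$, with $H$ sufficiently close to $2/d$. Then*
$$\mathbb P\{B_1((1,T)),\dots,B_k((1,T))\text{ are pairwise disjoint}\}=T^{-\zeta_k+o(1)}\qquad(T\to\infty),$$
*where, as $H\uparrow2/d$,*
$$\zeta_k=\frac{k(k-1)}4\,(2-Hd)+O\big((2-Hd)^{9/8}\big).$$

Setting $H=1/2$ in the leading term gives that of (1.1).

**Proof.** Put $\varepsilon=2/H-d$ and $T=e^{K/H}$. Lemma 2.2 applies to $k$ fields, so (3.1) proves the existence of an exponent $\xi_k$ in the variable $K$. Then $\zeta_k=H\xi_k$.

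Let $q_k$ be the probability that some pair of paths meets with both scales in $(-M,0)$. We show that
$$q_k=\binom k2\frac{\varepsilon M}2\,\big(1+O(\varepsilon^{1/8})\big).\tag{5.1}$$
Let $Z$ and $Z'$ be the normalized intersection local times of Section 4 for two different pairs, with both cones equal to $(0,\infty)$. By (4.6) and (4.9), each is positive with probability $\frac12\varepsilon M(1+O(\varepsilon^{1/8}))$.

We have $\mathbb E[ZZ']\le C(\varepsilon M)^2$. For disjoint pairs this follows from independence. If the pairs share $B_1$, the conditional variance of a coordinate of $B_1(s')-B_3(t')$, given $B_1(s)-B_2(t)$, is at least
$$c\big(\min(|s'|,|s'-s|)^{2H}+|t'|^{2H}\big).$$
The estimate in Lemma 4.4(iii) then applies with $z^\circ=(0,0)$ and $(s,0)$.

Lemma 4.5 also gives
$$\mathbb P\{0<Z\le v\}=\mathbb EZ\cdot\widehat{\mathbb E}[Z^{-1};Z\le v]\le C\varepsilon Mv^{1/2}.$$
With $v=(\varepsilon M)^{2/5}$, Markov's inequality yields
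$$\mathbb P\{Z>0,\ Z'>0\}\le C\varepsilon Mv^{1/2}+C(\varepsilon M)^2v^{-2}\le C(\varepsilon M)^{6/5}.$$
Bonferroni's inequality and Lemma 2.4 prove (5.1).

Finally, apply the proof of Lemma 4.6 to all $k$ fields. The events of the first kind now say that some pair meets, and there is an event of the second kind for each pair and each admissible pair of scales. The neighbor sums change only by a factor depending on $k$. Thus
$$\xi_k=(1+O(\varepsilon^{1/8}))\,\frac{q_k}M=\frac{k(k-1)}4\,\varepsilon+O(\varepsilon^{9/8}).$$
Multiplying by $H$ completes the proof. ∎
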